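\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-a}{Theorem A}
\newtheorem*{theorem-b}{Theorem B}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Scattering of large solutions]{On scattering of large solutions of the quartic Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the quartic Korteweg-de Vries equation whose data lie in the energy space and decay mildly on the left. We prove that every such solution converges in $H^1$ to a solution of the Airy equation on a half-line $x\le-\sigma t$. Up to the endpoint speed, this happens exactly on the half-lines where the amplitude tends to zero. We also show that the solution scatters in $\dot H^1(\R)$ if and only if its $L^\infty$ norm tends to zero. The data may be of any size, and no a priori bound in a scaling-critical norm is assumed.
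\end{abstract}

\maketitle

\section{Introduction}

We consider the initial value problem for the quartic Korteweg-de Vries equation,
\begin{equation}\label{eq}
\left\{
\begin{array}{ll}
\partial_tu+\partial_x^3u+\partial_x(u^4)=0, & \quad x,t\in\R,\\
u(x,0)=u_0(x),
\end{array}
\right.
\end{equation}
where $u$ is real-valued. Among the generalized KdV equations with an integer power, this is the only one that is both $L^2$-subcritical and not completely integrable. Its solutions conserve the mass and the energy,
\begin{equation*}
M=\int_\R u^2\dd x,\qquad E=\int_\R\Big(\frac12u_x^2-\frac15u^5\Big)\dd x.
\end{equation*}
The equation is invariant under $u\mapsto\kappa^{2/3}u(\kappa x,\kappa^3t)$. The critical spaces are therefore $\dot H^{-1/6}$ and $L^{3/2}$.

We will use two known results. Throughout, $S(t)=e^{-t\partial_x^3}$ is the Airy group.

\begin{theorem-a}[\cite{KPV2}]
For $u_0\in H^1(\R)$, problem \eqref{eq} has a global solution $u\in C(\R;H^1(\R))$, unique in the class of \cite{KPV2}. It conserves $M$ and $E$, preserves higher Sobolev regularity, and depends continuously on $u_0$ in $C([-T,T];H^1(\R))$ for every $T$.
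\end{theorem-a}

The Gagliardo-Nirenberg inequality then gives
\begin{equation}\label{gn}
\sup_t\|u_x(t)\|_2^2\lesssim M^7+|E|.
\end{equation}

\begin{theorem-b}[\cite{KPV1}, \cite{HHK}]
One has $\||D|^{1/6}S(t)f\|_{L^6(\R^2)}\lesssim\|f\|_2$. More generally, let $J$ be a compact interval and let $F\in C(J;L^2)$ vanish at $\min J$. If $\sum_k\|F(t_{k+1})-F(t_k)\|_2^2\le\Gamma^2$ for all partitions of $J$, then $\||D|^{1/6}S(t)F(t)\|_{L^6(\R\times J)}\lesssim\Gamma$.
\end{theorem-b}

The second assertion follows from the first and the embedding $V^2\subset U^6$ of \cite{HHK}.

\medskip

Equation \eqref{eq} has solitons $c^{1/3}Q(\sqrt c\,(x-ct))$, $c>0$, where $Q''+Q^4=Q$. The soliton resolution conjecture predicts that a solution splits into solitons moving to the right and a linear wave moving to the left.

The linear wave has been identified under smallness assumptions. Hayashi and Naumkin \cite{HN} proved scattering for small data in weighted spaces. Building on a bilinear estimate of Gr\"unrock \cite{Gr}, Tao \cite{T1} proved scattering for small data in $\dot H^{-1/6}$. He also showed that a perturbation of a soliton that is small in $H^1\cap\dot H^{-1/6}$ scatters. Koch and Marzuola \cite{KM} removed the $H^1$ assumption from this result. For perturbations that are small only in $H^1$, the asymptotic stability theorem of Martel and Merle \cite{MM} describes the region $x>\beta t$, $\beta>0$, but not the radiation.

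Much less is known for large data. C\^ote \cite{Co} constructed solutions with prescribed large scattering states. Virial estimates show that solutions decay near the origin along a sequence of times; see Mu\~noz and Ponce \cite{MP} and M\'endez, Mu\~noz, Poblete and Pozo \cite{MMPP}. Large data scattering is known for $L^2$-critical and supercritical powers in the defocusing case \cite{Do,FLPV}, and for the critical power below the mass of the ground state \cite{ZLL}. There the conservation laws control the critical norm. For slightly subcritical powers, Masaki and Segata \cite{MS1,MS2} obtained minimal non-scattering solutions and scattering criteria in terms of critical or weighted norms.

\medskip

In this work we ask whether the radiation emitted by a large solution of \eqref{eq} is a linear wave, and whether decay of the amplitude forces scattering. To our knowledge both questions were open. The difficulty is that $M$ and $E$ do not control $\dot H^{-1/6}$. Solitons can be arbitrarily small in $H^1$, so a solution of small amplitude may be strongly nonlinear at low frequencies. Moreover, radiation keeps arriving from a region where nothing is known about the solution.

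\section{Main Results}

We assume throughout that
\begin{equation}\label{data}
u_0\in H^1(\R)\cap L^q(-\infty,0)\quad\text{for some } 1\le q<\tfrac32,
\end{equation}
and we write $\Omega_\sigma(t)=\{x\in\R: x\le-\sigma t\}$.

Our first result says that a solution is asymptotically linear wherever its amplitude becomes small.

\begin{theorem}\label{main}
Let $A>0$ and $0<\sigma<\sigma'$. There is $\eta=\eta(A,\sigma,\sigma',q)>0$ with the following property. Suppose that $u_0$ satisfies \eqref{data} and that the solution of \eqref{eq} satisfies
\begin{equation}\label{hyp}
\sup_{t\ge0}\|u(t)\|_{H^1}\le A,\qquad \limsup_{t\to\infty}\|u(t)\|_{L^\infty(\Omega_\sigma(t))}<\eta.
\end{equation}
Then there is $u_+\in H^1(\R)$ such that
\begin{equation*}
\lim_{t\to\infty}\|u(t)-S(t)u_+\|_{H^1(\Omega_{\sigma'}(t))}=0.
\end{equation*}
\end{theorem}

By scaling we obtain a statement about every solution.

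\begin{corollary}\label{cor}
Let $u_0$ satisfy \eqref{data} and set
\begin{equation*}
\sigma_*=\inf\big\{\sigma>0:\ \|u(t)\|_{L^\infty(\Omega_\sigma(t))}\to0\ \text{ as } t\to\infty\big\}.
\end{equation*}
Then $\sigma_*\le C_q\,(M^7+|E|)^{6/7}$, and there is $u_+\in H^1(\R)$ such that
\begin{equation}\label{conv}
\lim_{t\to\infty}\|u(t)-S(t)u_+\|_{H^1(\Omega_{\sigma}(t))}=0\quad\text{for every }\sigma>\sigma_*.
\end{equation}
If $0<\sigma<\sigma_*$, this convergence fails for every $u_+\in H^1(\R)$.
\end{corollary}

Our second theorem characterizes scattering on the whole line.

\begin{theorem}\label{main2}
Let $u_0$ satisfy \eqref{data}. The following are equivalent.
\begin{itemize}
\item[(i)] $\|u(t)\|_{L^\infty(\R)}\to0$ as $t\to\infty$.
\item[(ii)] There is $u_+\in H^1(\R)$ such that $\|\partial_x(u(t)-S(t)u_+)\|_{L^2(\R)}\to0$ as $t\to\infty$.
\end{itemize}
In this case $\|u(t)-S(t)u_+\|_{H^1(|x|\ge\varepsilon t)}\to0$ for every $\varepsilon>0$.
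\end{theorem}

We add some comments.

\begin{remark}
We do not prove the soliton resolution conjecture. It predicts $\sigma_*=0$, and we do not know whether this always holds. Corollary \ref{cor} shows that the only possible obstruction is a part of the solution that fails to decay in amplitude and travels to the left. The breathers of the modified KdV equation behave in this way. We also make no claim about the soliton region.
\end{remark}

\begin{remark}
Condition \eqref{data} allows every exponent below the critical one. It requires no decay on the right, and $\eta$ does not depend on the $L^q$ norm of $u_0$. For instance, if $\|u_0-Q\|_{H^1}\le\delta$, the stability of $Q$ (see \cite{MM}) gives $\limsup_t\|u(t)\|_{L^\infty(x\le0)}\lesssim\delta$. Hence $\sigma_*\to0$ as $\delta\to0$, however large $u_0-Q$ is in $\dot H^{-1/6}$.
\end{remark}

\begin{remark}
The proof has three parts. A virial functional at scale $t$ shows that the radiation entering a cone is square summable in time. An estimate on rectangles, whose vertical side is selected by the maximal function, controls the low frequencies. Finally we count the time intervals on which the solution is almost linear, and we show that a slight narrowing of the cone halves their number.

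Several tools come from earlier work. The virial functional is built from Kato's identities \cite{Ka}. It combines mass and energy, as in \cite{T2}, and it is a nonlinear version of the propagation estimates of scattering theory \cite{Gra}. The bilinear estimate is proved by the interaction method of Planchon and Vega \cite{PV}, in the density-flux form of Ifrim and Tataru \cite{IT}. The use of a pair of transversal waves in the quartic term goes back to \cite{Gr,T1}, and the normal form to Shatah \cite{Sh}. The last step resembles the hole-filling iteration of elliptic theory.
\end{remark}

Section \ref{s3} contains the proofs of Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{main2} is proved in Section \ref{s4}.

\medskip

\noindent{\bf Notation.} We set $\cL=\partial_t+\partial_x^3$. The letter $J$ denotes a compact time interval with left endpoint $t_0$, and
\begin{equation*}
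\cD g(t)=\int_{t_0}^tS(t-t')g(t')\dd t'.
\end{equation*}
The norms $L^p$ and $L^p_tL^r_x$ of space-time functions are taken over $\R\times J$. Fourier supports refer to the variable $x$. We write $a^z(x,t)=a(x+z,t)$ and $y=-x/t$. A linear wave of frequency $\xi$ travels along the ray $y=3\xi^2$.

\section{Proof of Theorem \ref{main}}\label{s3}

Fix equally spaced speeds $\sigma<\sigma_1<\sigma_2<\sigma_3<\sigma'$. Fix also $\alpha\in(\frac16,\frac15)$ with $\alpha\le\frac1q-\frac12$. Unless we say otherwise, implicit constants depend only on $A,\sigma,\sigma',q$. We will take $\eta\le1$ small in terms of these quantities. By \eqref{hyp} there is $T_1\ge1$ such that
\begin{equation}\label{small}
|u(x,t)|\le\eta\quad\text{for } x\in\Omega_\sigma(t),\ t\ge T_1.
\end{equation}

\subsection{Linear and bilinear estimates}

For a complex-valued $a\in C(J;L^2)$ with bounded Fourier support and $\cL a\in L^1_tL^2_x$, let
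\begin{equation*}
N(a)^2=\|a\|_{L^\infty_tL^2_x}^2+\sup_{z\in\R}\|a^z\,\cL a\|_{L^1}.
\end{equation*}
This quantity is invariant under translations in $x$, and $N(k*a)\le\|k\|_1N(a)$.

\begin{lemma}\label{bil}
There is an absolute constant $\theta_0\in(0,\frac1{10})$ with the following property. Let $a$ and $b$ have Fourier supports in $\{|\xi-\lambda|\le r\}$ and $\{|\xi-\mu|\le r\}$, respectively, where $r>0$.
\begin{itemize}
\item[(i)] If $r\le\theta_0(|\lambda|-|\mu|)$, then $\|ab\|_{L^2}^2\lesssim(\lambda^2-\mu^2)^{-1}N(a)^2N(b)^2$.
\item[(ii)] If $c\ge0$ and $0<r|\lambda|\le\theta_0(3\lambda^2-c)$, then
\begin{equation*}
\sup_{x_0}\int_J|a(x_0-ct,t)|^2\dd t\lesssim(3\lambda^2-c)^{-1}N(a)^2.
\end{equation*}
\end{itemize}
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{dens}
\partial_t|a|^2=\partial_x\big(3|a_x|^2-\partial_x^2|a|^2\big)+2\operatorname{Re}(\bar a\,\cL a).
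\end{equation}
Differentiate $\iint_{x<x'}|b(x)|^2|a^z(x')|^2\dd x\dd x'$ in time. The terms containing $\partial_x^2$ cancel, and integration over $J$ gives
\begin{equation*}
\|a^z_xb\|_{L^2}^2-\|a^zb_x\|_{L^2}^2\lesssim N(a)^2N(b)^2.
\end{equation*}
Now $a_x-i\lambda a=k*a$ with $\|k\|_1\le Cr$, and similarly for $b$. The finite quantity $B=\sup_z\|a^zb\|_{L^2}$ therefore satisfies
\begin{equation*}
\big((|\lambda|-Cr)^2-(|\mu|+Cr)^2\big)B^2\lesssim N(a)^2N(b)^2.
\end{equation*}
This proves (i) if $\theta_0$ is small.

For (ii), integrate \eqref{dens} over $x<x_0-ct$ and over $J$. We obtain
\begin{equation*}
\int_J\big(|a_x|^2-2\operatorname{Re}(\bar aa_{xx})-c|a|^2\big)(x_0-ct,t)\dd t\lesssim N(a)^2.
\end{equation*}
Let $B'$ be the supremum in (ii). The left side is at least
\begin{equation*}
(3\lambda^2-c)\int_J|a(x_0-ct,t)|^2\dd t-Cr|\lambda|B'.
\end{equation*}
Taking the supremum in $x_0$ finishes the proof.
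\end{proof}

Set $\theta=\theta_0/200$. From now on $\lambda$ ranges over $\{\pm(1+\theta)^k:k\in\mathbb Z\}$. Let $P_\lambda=\phi(D/\lambda)$ be a smooth partition of unity, with symbols supported in $I_\lambda=\{|\xi-\lambda|\le\theta|\lambda|\}$.

A \emph{$\lambda$-atom} is a function $a$ as above with Fourier support in $I_\lambda$. Its size is
\begin{equation*}
[a]=N(a)+|\lambda|^{1/6}\|a\|_{L^6}.
\end{equation*}
Let $\|f\|_{Y_\lambda}$ be the infimum of $\sum_k[a_k]$ over all decompositions $f=\sum_ka_k$ into countably many $\lambda$-atoms. For $\frac13\le s\le1$ define
\begin{equation*}
c^s_\lambda=\min\{|\lambda|^\alpha,|\lambda|^{-s}\},\qquad
\|U\|_{X^s(J)}=\sup_\lambda\frac{\|P_\lambda U\|_{Y_\lambda}}{c^s_\lambda}+\|\cL U\|_{L^2_tH^{-1}_x}.
\end{equation*}
We abbreviate $X=X^{1/3}$ and $c_\lambda=c_\lambda^{1/3}$. The following facts are immediate from Theorem B and Lemma \ref{bil}.
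\begin{itemize}
\item If $f$ has Fourier support in $I_\lambda$, then $[S(t)f]\lesssim\|f\|_2$.
\item Restriction to a subinterval does not increase these norms. Extension to a larger interval by the free evolution increases them by at most a constant factor.
\item $\|U\|_{L^6}+\|U\|_{L^\infty_t(L^2_x\cap L^4_x)}\lesssim\|U\|_X$, since $\alpha>\frac16$.
\item If $|\lambda|\ge1.01|\mu|$, then $\|fg\|_{L^2}\lesssim|\lambda|^{-1}\|f\|_{Y_\lambda}\|g\|_{Y_\mu}$.
\end{itemize}

\begin{lemma}\label{duh}
Let $g\in L^1_tL^2_x$ have Fourier support in a closed set $I\subset I_\lambda$. Suppose that $\|ag\|_{L^1}\le\Gamma[a]$ for all $\lambda$-atoms $a$ with Fourier support in $I$. Then $[\cD g]\lesssim\Gamma$, and for every partition $\{J_k\}$ of $J$,
\begin{equation}\label{var}
\sum_k\Big\|\int_{J_k}S(-t)g(t)\dd t\Big\|_2^2\lesssim\Gamma^2.
\end{equation}
The hypothesis holds with $\Gamma=\|g\|_{L^1_tL^2_x}$ and with $\Gamma=C|\lambda|^{-1}\|g\|_{L^1_xL^2_t}$.
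\end{lemma}

\begin{proof}
Let $f_k$ be the integrals in \eqref{var}. Testing against free waves gives $\|\sum_k\pm f_k\|_2\lesssim\Gamma$ for every choice of signs. Averaging the square over the signs gives \eqref{var}.

By Theorem B, the function $a=\cD g$ satisfies $\|a\|_{L^\infty_tL^2_x}+|\lambda|^{1/6}\|a\|_{L^6}\lesssim\Gamma$. Applying the hypothesis to the translates of $a$ yields $[a]\lesssim\Gamma+(\Gamma[a])^{1/2}$. Since $[a]$ is finite, $[a]\lesssim\Gamma$. The last assertion follows from H\"older's inequality and Lemma \ref{bil}(ii) with $c=0$.
\end{proof}

\subsection{The quartic term}

We call a cutoff $\chi$ \emph{admissible} if $\chi\equiv1$, or if $J\subset[1,\infty)$ and
\begin{equation*}
0\le\chi\le1,\qquad|\partial_x^k\chi|\le C_kt^{-3k/4},\qquad|\partial_t\chi|\le C_1t^{-3/4},
\end{equation*}
with fixed constants $C_k$.

\begin{lemma}\label{quint}
Let $\chi$ be admissible, let $\frac13\le s\le1$, and set $d^s_\lambda=\min\{|\lambda|^{4\alpha-1/2},|\lambda|^{-s-1/6}\}$. For every $\lambda_0$-atom $a$,
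\begin{equation*}
\|a\,P_{\lambda_0}\partial_x(\chi U^4)\|_{L^1}\lesssim d^s_{\lambda_0}\,\|U\|_{X^s}^4\,[a].
\end{equation*}
\end{lemma}

\begin{proof}
Assume $\|U\|_{X^s}=[a]=1$. We expand into the terms
\begin{equation*}
g=P_{\lambda_0}\partial_x(\chi U_1U_2U_3U_4),\qquad U_i=P_{\lambda_i}U.
\end{equation*}
Let $n_-$ and $n_+$ be the smallest and the largest of $|\lambda_0|,\dots,|\lambda_4|$. We call the term exceptional if $n_+<1.01n_-$ or $|\lambda_0|>8\max_{i\ge1}|\lambda_i|$.

For a non-exceptional term, we place the two extreme frequencies in the bilinear estimate and the other three in $L^6$. This gives
\begin{equation*}
\|ag\|_{L^1}\lesssim|\lambda_0|\sup_z\|a^zU_1U_2U_3U_4\|_{L^1}\lesssim\frac{|\lambda_0|}{n_+}\prod_{i=1}^4c^s_{\lambda_i}\ {\prod_i}'\,|\lambda_i|^{-1/6},
\end{equation*}
where $\prod'$ runs over the three intermediate indices. Write $\underline n=\min\{n,1\}$. Depending on whether $|\lambda_0|$ is the smallest, an intermediate or the largest frequency, the sum over $\lambda_1,\dots,\lambda_4$ is bounded by a constant times
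\begin{equation*}
|\lambda_0|\sum_{n\ge|\lambda_0|}\frac{c^s_n}{n}\,\underline n^{\,3\alpha-\frac12},\qquad
|\lambda_0|^{\frac56}\,\underline{|\lambda_0|}^{\,\alpha}\sum_{n\ge|\lambda_0|}\frac{c^s_n}{n}\,\underline n^{\,2\alpha-\frac13},\qquad
\underline{|\lambda_0|}^{\,4\alpha-\frac12}.
\end{equation*}
For $|\lambda_0|\le1$ all three are $O(|\lambda_0|^{4\alpha-1/2})$. For $|\lambda_0|\ge1$ the second is $O(|\lambda_0|^{-s-1/6})$. In the first and third cases, one of the factors $U_i$ placed in $L^6$ has frequency at least $|\lambda_0|/8$, which gives an additional factor $|\lambda_0|^{-s-1/6}$.

For an exceptional term, the Fourier support of $U_1U_2U_3U_4$ is at distance at least $|\lambda_0|/4$ from $I_{\lambda_0}$. Indeed, if $n_+<1.01n_-$, the sum of the four frequencies is close to one of $0,\pm2\lambda_0,\pm4\lambda_0$. The other case is clear. Thus $g=0$ if $\chi\equiv1$. Otherwise we may replace $\chi$ by its smooth projection to $|\xi|\ge|\lambda_0|/8$, and Bernstein's inequality gives, for every $k\ge2$,
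\begin{equation*}
\|g\|_{L^1_tL^2_x}\lesssim_k|\lambda_0|^{5/2}\prod_{i=1}^4c^s_{\lambda_i}\int_1^\infty(1+|\lambda_0|t^{3/4})^{-k}\dd t.
\end{equation*}
The sum of these terms is $O(\min\{|\lambda_0|^{7/6},|\lambda_0|^{-2}\})$.
\end{proof}

The next result replaces smallness in $X$ by smallness in $L^\infty$.

\begin{proposition}\label{gain}
For all $K,\varepsilon>0$ there is $\eta>0$ with the following property. Let $\|U\|_{X(J)}\le K$ and let $\chi$ be admissible. Assume that $|U(x,t)|\le\eta$ whenever $\operatorname{dist}(x,\operatorname{supp}\chi(t))\le t^{3/4}$, and that $t_0\ge1/\eta$ unless $\chi\equiv1$. Then
\begin{equation*}
\|\cD\,\partial_x(\chi U^4)\|_{X(J)}\le\varepsilon.
\end{equation*}
\end{proposition}

\begin{proof}
First, $\|\partial_x(\chi U^4)\|_{L^2_tH^{-1}_x}\le\eta\|U\|_{L^6}^3\lesssim\eta K^3$. Next, $d^{1/3}_\lambda/c_\lambda\to0$ as $|\lambda|\to0$ and as $|\lambda|\to\infty$. So Lemmas \ref{duh} and \ref{quint} dispose of all but finitely many $\lambda_0$. For each remaining $\lambda_0$, the bounds in the proof of Lemma \ref{quint} form a convergent series that does not depend on $U$, $\chi$ or $J$. We may therefore discard all but finitely many of its terms.

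It remains to treat one term with $\Lambda^{-1}\le|\lambda_i|\le\Lambda$ for $0\le i\le4$, where $\Lambda=\Lambda(K,\varepsilon)$. We show that its contribution is $O(\eta^{3/8})$. Constants may now depend on $K$ and $\Lambda$.

\smallskip
\emph{The resonant set.} For $\xi_1,\dots,\xi_4$ put $\xi_0=\sum_{i=1}^4\xi_i$ and $\Phi=\xi_0^3-\sum_{i=1}^4\xi_i^3$. Suppose that $\Phi=0$ and that none of the five numbers vanishes.

Then no four of $-\xi_0,\xi_1,\dots,\xi_4$ have the same modulus $r$. Otherwise their sum would be $kr$ with $k\in\{0,\pm2,\pm4\}$, the fifth number would be $-kr$, and $\Phi=0$ would force $k=k^3$, that is, $k=0$.

Hence $|\xi_i|\ne|\xi_0|$ for at least two indices $i\ge1$. For one of them, the other three of $|\xi_1|,\dots,|\xi_4|$ are not all equal, since otherwise all four would be equal. By compactness there is $c>0$ such that, whenever all five moduli lie in $[(2\Lambda)^{-1},2\Lambda]$, one of the following holds:
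\begin{itemize}
\item[(a)] $|\Phi|\ge c$;
\item[(b)] after relabeling $\xi_1,\dots,\xi_4$, we have $\big||\xi_0|-|\xi_1|\big|\ge c$ and $\big||\xi_2|-|\xi_3|\big|\ge c$.
\end{itemize}

We split each $P_{\lambda_i}$ into finitely many smooth multipliers $\Pi_i$, supported in intervals of radius $\rho$. Here $\rho$ is small in terms of $c$, $\theta_0$ and $\Lambda$. It suffices to consider
\begin{equation*}
g=\Pi_0\partial_x(\chi U_1U_2U_3U_4),\qquad U_i=\Pi_iU.
\end{equation*}
Each $U_i$ is bounded in $Y_{\lambda_i}$ and in $L^\infty$, and $\cL U_i$ is bounded in $L^2$. Since the kernels are Schwartz functions and $t^{-3/4}\le\eta^{3/4}$ when $\chi\not\equiv1$, we have
\begin{equation}\label{pt}
|U_i(x+z,t)|\lesssim\eta^{3/4}(1+|z|)\quad\text{for } x\in\operatorname{supp}\chi(t),\ z\in\R.
\end{equation}

Let $\xi_1,\dots,\xi_4$ be the centers of the last four intervals. If their sum is at distance at least $6\rho$ from the center of the first interval, only frequencies of $\chi$ larger than $\rho/2$ contribute. Then $\|g\|_{L^1_tL^2_x}\lesssim\eta$. Otherwise (a) or (b) applies.

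\smallskip
\emph{Case} (b). Let $a$ be an atom with Fourier support in that of $\Pi_0$. By Lemma \ref{bil}(i) and \eqref{pt},
\begin{equation*}
\|ag\|_{L^1}\lesssim\sup_z\|a^zU_1\|_{L^2}\,\|U_2U_3\|_{L^2}\,\|\chi U_4\|_{L^\infty}\lesssim\eta^{3/4}[a].
\end{equation*}
We conclude by Lemma \ref{duh}.

\smallskip
\emph{Case} (a). Let $\mathcal T$ be a quadrilinear Fourier multiplier with a smooth, compactly supported symbol that equals $i/\Phi$ on the product of the four intervals. Then $\mathcal T(U_1,\dots,U_4)=\int k(z)\prod_iU_i^{z_i}\dd z$ with $k$ a Schwartz function. The function $B=\Pi_0\partial_x\big(\chi\mathcal T(U_1,\dots,U_4)\big)$ satisfies $\cL B=g+g_1+g_2$, where
\begin{equation*}
g_1=\Pi_0\partial_x\big([\cL,\chi]\mathcal T(U_1,\dots,U_4)\big),\qquad
g_2=\sum_{i=1}^4\Pi_0\partial_x\big(\chi\mathcal T(\dots,\cL U_i,\dots)\big).
\end{equation*}
We bound one factor by \eqref{pt} and the others in $L^6$, $L^\infty$ or $L^\infty_tL^2_x$. This gives
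\begin{equation*}
\|B\|_{L^2}+\|B\|_{L^\infty_tL^2_x}+\|B\|_{L^6}\lesssim\eta^{3/4},\qquad\|\cL B\|_{L^2}\lesssim1.
\end{equation*}
Hence $[B]\lesssim\eta^{3/8}$. The same bound in $L^2$, together with $t^{-3/4}\in L^2(1,\infty)$, gives $\|g_1\|_{L^1_tL^2_x}\lesssim\eta^{3/4}$. For $g_2$ we place $\cL U_i$ in $L^2$, place $a$ and two other factors in $L^6$, and use \eqref{pt} for the last factor. This gives $\|ag_2\|_{L^1}\lesssim\eta^{3/4}[a]$. Since
\begin{equation*}
\cD g=B-S(t-t_0)B(t_0)-\cD(g_1+g_2),
\end{equation*}
Lemma \ref{duh} finishes the proof.
\end{proof}

\subsection{A virial estimate}

For smooth solutions and smooth bounded weights $\varphi(x,t)$, integration by parts gives
\begin{align}
\frac{\mathrm d}{\mathrm dt}\int\varphi u^2&=\int(\varphi_t+\varphi_{xxx})u^2+\int\varphi_x\Big(-3u_x^2+\frac85u^5\Big),\label{k1}\\
\frac{\mathrm d}{\mathrm dt}\int\varphi\Big(u_x^2-\frac25u^5\Big)&=\int(\varphi_t+\varphi_{xxx})\Big(u_x^2-\frac25u^5\Big)+\int\varphi_x\big(-3u_{xx}^2+16u^3u_x^2-u^8\big).\label{k2}
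\end{align}
The integrated inequalities that we deduce from them extend to $H^1$ solutions by Theorem A and weak lower semicontinuity.

Let $R=3u_{xx}+yu$. For a time interval $I\subset[T_1,\infty)$ define
\begin{equation*}
m(I)=\int_I\int_{\sigma_1\le y\le\sigma'}(R^2+u^8)\dd x\,\frac{\mathrm dt}t.
\end{equation*}

\begin{lemma}\label{virial}
If $\eta$ is small enough, then $m([T_1,\infty))<\infty$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty((\sigma,\infty))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[\sigma_1,\sigma']$. Define bounded functions $\varphi_1,\varphi_2$ by $\varphi_1'=\zeta^2$ and $\varphi_2'=-y\zeta^2$. The functional
\begin{equation*}
\mathcal V(t)=\int_\R\Big(3\varphi_1(y)\Big(u_x^2-\frac25u^5\Big)+\varphi_2(y)u^2\Big)\dd x
\end{equation*}
is bounded. Write $p=u_x$ and $\zeta=\zeta(y)$. From \eqref{k1}, \eqref{k2} and the identity $9u_{xx}^2-6yp^2+y^2u^2=R^2-3y(u^2)_{xx}$, we get
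\begin{equation}\label{dV}
t\,\mathcal V'(t)=\int\zeta^2\Big(R^2+3u^8-48u^3p^2+\frac{14}5yu^5\Big)\dd x+O(t^{-2}).
\end{equation}

Set $\mathcal R=\|\zeta R\|_2+t^{-1}$ and $\omega=3p^2+yu^2$. On the support of $\zeta$ we have $\omega\sim u^2+p^2$. Since $\omega_x=2pR-u^2/t$,
\begin{equation}\label{om}
\|\zeta\omega\|_\infty\lesssim\mathcal R,\qquad\int\zeta^2\omega^3\dd x\lesssim\mathcal R^2.
\end{equation}
Let $\gamma(p)=p^4/(1+\eta^{-2/3}p^2)$, and let $\Gamma$ be its primitive vanishing at $0$. Then
\begin{equation*}
\gamma\le\eta^{1/3}|p|^3,\qquad0\le p^4-\gamma\le\eta^{-2/3}p^6,\qquad|\Gamma|\le|p|^3.
\end{equation*}
For any weight $\psi=\zeta^2y^j$ with $j\in\mathbb Z$, integration by parts gives
\begin{align*}
\int\psi\,yu\gamma(p)&=\int\psi\,\gamma(p)R+3\int\psi_x\Gamma(p),\\
\int\psi\,yu^3p^2&=2\int\psi\,up^4+\int\psi\,u^2p^2R+\int\psi_xu^2p^3,\\
\int\psi\,yu^5&=12\int\psi\,u^3p^2+\int\psi\,u^4R+3\int\psi_xu^4p.
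\end{align*}
By \eqref{small} and \eqref{om}, the terms containing $R$ are $O(\eta^{1/3}\mathcal R^2)$, and so is $\int\psi u(p^4-\gamma)$. The terms containing $\psi_x$ are bounded by
\begin{equation*}
Ct^{-1}\|\zeta\omega\|_\infty\int_{\operatorname{supp}\zeta}(|u|+|p|)\dd x\lesssim t^{-1/2}\mathcal R.
\end{equation*}
We use the three identities in order, with suitable values of $j$. They show that the last two terms in the integral in \eqref{dV} contribute $O(\eta^{1/3}\mathcal R^2+t^{-1/2}\mathcal R)$. For small $\eta$,
\begin{equation*}
t\,\mathcal V'(t)\ge\frac12\int\zeta^2(R^2+u^8)\dd x-\frac Ct.
\end{equation*}
Dividing by $t$ and integrating proves the lemma.
\end{proof}

\subsection{An estimate on rectangles}

\begin{proposition}\label{rect}
There is $K_0=K_0(A,\sigma,\sigma',q)$ with the following property. If $\eta$ is small enough, then for every sufficiently large $T$ there is $v$ such that
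\begin{equation*}
v=u\ \text{ on }(-\infty,-\sigma_1T]\times[0,T],\qquad\|v\|_{X([0,T])}\le K_0.
\end{equation*}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the boundary.} Apply \eqref{k2} with a nondecreasing weight $\varphi(x/T)$ such that $\varphi'=1$ on $[-\sigma',0]$. It follows that
\begin{equation*}
\mathcal W(x)=\int_0^T\big(u^2+u_x^2+\mathbf 1_{[-\sigma'T,0]}u_{xx}^2\big)\dd t\quad\text{satisfies}\quad\|\mathcal W\|_1\lesssim T.
\end{equation*}
By the weak type maximal inequality, there is $x_0\in[-\sigma_1T+1,-\sigma T-1]$ such that
\begin{equation}\label{max}
\int_{|x-x_0|\le\ell}\mathcal W\dd x\lesssim\ell\quad\text{for all }\ell>0.
\end{equation}

Let $\chi_0$ be a translate of a fixed smooth function, with $0\le\chi_0\le1$, equal to $1$ for $x\le x_0-1$ and to $0$ for $x\ge x_0+1$. Set $v=\chi_0u$. For large $T$ we have $\|v(0)\|_q\le1$. We also have $|v|\le\eta$ on $\R\times[0,T]$. This follows from \eqref{small} for $t\ge T_1$, and from the compactness of $u([0,T_1])$ in $H^1$ for $t\le T_1$. Moreover,
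\begin{equation*}
\cL v+\partial_x(v^4)=G:=\chi_0'''u+3\partial_x(\chi_0'u_x)+\chi_0'u^4+\partial_x\big((\chi_0^4-\chi_0)u^4\big).
\end{equation*}
The function $G$ is supported in $|x-x_0|\le1$, and $\|G\|_{L^2}\lesssim1$ by \eqref{max}. We claim that $w=S(t)v(0)+\cD G$ satisfies
\begin{equation}\label{w}
\|w\|_{X^1([0,T])}\lesssim1.
\end{equation}
For $S(t)v(0)$ this follows from Bernstein's inequality. For $P_\lambda\cD G$ with $|\lambda|\ge1$ it follows from Lemma \ref{duh}. To treat $|\lambda|<1$ we translate so that $x_0=0$.

\smallskip
\emph{Step 2: the moments of $G$.} Let $n_j(t)=\mathbf 1_{[0,T]}\int x^jG\dd x$ for $j=0,1$. Let $Q_\tau$ be the projection to time frequencies of modulus at most $\tau$. We show that
\begin{equation}\label{mom}
\|Q_\tau n_j\|_{L^2(\R)}\lesssim\tau^{(2-j)/5}\quad\text{for all }\tau>0.
\end{equation}
This is clear for $\tau\ge1$, so let $\tau<1$.

The terms of $n_j$ containing $u^4$ are bounded in $L^1_t$ by \eqref{max}, and they contribute $O(\tau^{1/2})$. The rest is $\int u\kappa_j\dd x$, where $\kappa_0=\chi_0'''$ and $\kappa_1=x\chi_0'''+3\chi_0''$. The moments of $\kappa_j$ of order less than $k=2-j$ vanish. Hence the third primitive of $\kappa_j$ that vanishes for $x\le-1$ is a polynomial of degree at most $2-k$ for $x\ge1$.

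Multiply this primitive by a smooth cutoff at scale $\ell\ge1$ that equals $1$ on $[-\ell,\ell]$. We get a function $\varphi$, supported in $[-2\ell,2\ell]$, with
\begin{equation*}
|\varphi|\lesssim\ell^{2-k},\qquad|\varphi'|\lesssim\mathbf 1_{[-1,1]}+\ell^{1-k},\qquad|\varphi'''-\kappa_j|\lesssim\ell^{-1-k}.
\end{equation*}
By \eqref{eq},
\begin{equation*}
\int u\kappa_j=\frac{\mathrm d}{\mathrm dt}\int u\varphi-\int u^4\varphi'-\int u(\varphi'''-\kappa_j).
\end{equation*}
By \eqref{max}, the three integrals on the right are $O(\ell^{3-k})$ in $L^2_t$, $O(\ell^{2-k})$ in $L^1_t$, and $O(\ell^{-k})$ in $L^2_t$, respectively. The first is also $O(\ell^{5/2-k})$ at $t=0$ and $t=T$, which controls the Dirac masses produced by $\mathbf 1_{[0,T]}$. Therefore
\begin{equation*}
\Big\|Q_\tau\Big(\mathbf 1_{[0,T]}\int u\kappa_j\Big)\Big\|_2\lesssim\tau\ell^{3-k}+\tau^{1/2}\ell^{5/2-k}+\ell^{-k}.
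\end{equation*}
The choice $\ell=\tau^{-1/5}$ gives \eqref{mom}.

\smallskip
\emph{Step 3: low frequencies.} Fix an even $\varrho\in C_c^\infty(-1,1)$ with integral $1$. Then
\begin{equation*}
G=n_0\varrho-n_1\varrho'+\partial_x^2G_2,
\end{equation*}
where $G_2$ is supported in $|x|\le1$ and bounded in $L^2$. By Lemma \ref{duh}, the last term contributes $O(|\lambda|)$ to $\|P_\lambda\cD G\|_{Y_\lambda}$. Put $\tau_0=8|\lambda|^3$. By the same lemma and \eqref{mom}, the source $(Q_{\tau_0}n_j)P_\lambda\varrho^{(j)}$ contributes
\begin{equation*}
O\big(|\lambda|^{j-1}\tau_0^{(2-j)/5}\big)=O(|\lambda|^{1/5}).
\end{equation*}

Now let $\tau=2^l\tau_0$ with $l\ge0$, and let $f=((Q_{2\tau}-Q_\tau)n_j)P_\lambda\varrho^{(j)}$. On the space-time Fourier support of $f$, the symbol of $\cL$ has modulus comparable to $\tau$. Dividing by it, we get a solution $b$ of $\cL b=f$ on $\R^2$. With $\beta=\tau^{-1/2}\|f\|_{L^2(\R^2)}$,
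\begin{equation*}
\|b\|_{L^2}\lesssim\tau^{-1/2}\beta,\qquad\|b\|_{L^\infty_tL^2_x}\lesssim\beta,\qquad\|b\|_{L^6}^6\lesssim\tau^{-1}\lambda^2\beta^6\lesssim|\lambda|^{-1}\beta^6.
\end{equation*}
Thus $[b]\lesssim\beta$, and $\cD f=b-S(t)b(0)$ has $Y_\lambda$ norm $O(\beta)$. By \eqref{mom},
\begin{equation*}
\beta\lesssim|\lambda|^{j+1/2}\tau^{(2-j)/5-1/2}.
\end{equation*}
The sum over $l$ is $O(|\lambda|^{1/5})$. Since $\alpha<\frac15$, this proves \eqref{w}.

\smallskip
\emph{Step 4: the nonlinear part.} Let $V=v-w=-\cD\,\partial_x(v^4)$. Suppose that $\|V\|_{X([0,t])}\le1$, and let $t'=\min\{t+1,T\}$.

On $[t,t']$ write $V=S(\cdot-t)V(t)+V'$. Then $\|P_\lambda\cL V'\|_{L^\infty_tL^2_x}\lesssim\min\{|\lambda|,1\}$. By \eqref{w} and the $H^1$ bound for $v$, we also have $\|P_\lambda V'\|_{L^\infty_tL^2_x}\lesssim|\lambda|^{-1}$ for $|\lambda|\ge1$. Using Lemma \ref{duh} for $|\lambda|\le1$ and Bernstein's inequality for $|\lambda|\ge1$, we obtain
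\begin{equation*}
[P_\lambda V']\lesssim\min\{|\lambda|,|\lambda|^{-1/2}\}.
\end{equation*}
Hence $\|v\|_{X([0,t'])}\le K_1$, where $K_1$ depends only on $A,\sigma,\sigma',q$.

For small $\eta$, Proposition \ref{gain} with $\chi\equiv1$ now gives $\|V\|_{X([0,t'])}\le1$. Starting from $t=0$, we reach $t=T$ in finitely many steps. Together with \eqref{w}, this proves the proposition.
\end{proof}

Fix $T_2\ge\max\{T_1,1/\eta\}$ such that Proposition \ref{rect} applies for all $T\ge T_2$.

\subsection{Passing to a narrower cone}

Let $\varsigma\ge\sigma_2$ and $0<h\le1$, with $\varsigma+7h\le\sigma'$. Let $J=[t_0,t_1]$ with $t_0\ge\max\{T_2,h^{-8}\}$. By translating and dilating fixed monotone profiles we define the following.
\begin{itemize}
\item A cutoff $\chi=\Psi(y)$, equal to $0$ for $y\le\varsigma+h$ and to $1$ for $y\ge\varsigma+2h$.
\item A Fourier multiplier $P$, with symbol equal to $1$ for $3\xi^2\le\varsigma+4h$ and to $0$ for $3\xi^2\ge\varsigma+5h$.
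\item A cutoff $\tilde\chi$, equal to $0$ for $y\le\varsigma+6h$ and to $1$ for $y\ge\varsigma+7h$.
\end{itemize}
Since $ht\ge t^{3/4}$, the cutoff $\chi$ is admissible with constants independent of $h$. Also, every point within distance $t^{3/4}$ of $\operatorname{supp}\chi(t)$ lies in $\Omega_\varsigma(t)$.

A computation gives $\cL(\chi u)=-\partial_x(\chi u^4)+g$, where
\begin{equation*}
g=-\frac{\Psi'(y)}t(R+u^4)+3\chi_{xx}u_x+\chi_{xxx}u.
\end{equation*}
This function is supported in the zone $Z=\{\varsigma+h\le y\le\varsigma+2h\}$, and
\begin{equation}\label{g}
\|g(t)\|_{H^{-1}}\lesssim1,\qquad\int_Jt\|g(t)\|_2^2\dd t\lesssim h^{-2}m(J)+h^{-6}t_0^{-2}.
\end{equation}
By Duhamel's formula, $u$ coincides on $\Omega_{\varsigma+7h}(t)$, for $t\in J$, with
\begin{equation}\label{Up}
U'=S(t-t_0)(\chi u)(t_0)+\cD(1-P)g-\cD\,\partial_x(\chi u^4)+e,\qquad e=\tilde\chi\,\cD Pg.
\end{equation}

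\begin{lemma}\label{parts}
With constants independent of $h$, $\varsigma$ and $J$,
\begin{align}
\|S(t-t_0)(\chi u)(t_0)\|_{X^1(J)}&\lesssim1,\label{pa}\\
\|\cD(1-P)g\|_{X^1(J)}&\lesssim h^{-3}m(J)^{1/2}+h^{-5}t_0^{-1},\label{pb}\\
\|e\|_{X^1(J)}\lesssim t_0^{-1},\qquad\|e(t)\|_{H^1}&\lesssim t^{-1}.\label{pc}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{pa}, the frequencies $|\lambda|\ge1$ are controlled by the $H^1$ bound. For $|\lambda|\le1$, take $v$ from Proposition \ref{rect} with $T=t_0$, so that $(\chi u)(t_0)=(\chi v)(t_0)$. The function $\chi(t_0)$ is monotone and bounded, so its part at frequencies comparable to $|\mu|$ has $L^2$ norm $O(|\mu|^{-1/2})$. Bernstein's inequality gives
\begin{equation*}
\|P_\lambda(\chi P_\mu v)(t_0)\|_2\lesssim\min\{1,|\lambda/\mu|^{1/2}\}\,K_0c_\mu.
\end{equation*}
The sum over $\mu$ is $O(|\lambda|^\alpha)$.

For \eqref{pb}, note that $(1-P)P_\lambda$ vanishes unless $|\lambda|\gtrsim1$, and that its kernel has $L^1$ norm $O(h^{-1})$. Let $a$ be a $\lambda$-atom with Fourier support in $\{3\xi^2\ge\varsigma+4h\}$. For $\varsigma+h\le c\le\varsigma+2h$ we have
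\begin{equation*}
\int_J|a^z(-ct,t)|^2\dd t\lesssim h^{-3}\lambda^{-2}[a]^2.
\end{equation*}
If $3\lambda^2\ge2\sigma'$, this is Lemma \ref{bil}(ii). Otherwise we first split $a$ into $O(h^{-1})$ pieces whose Fourier supports have length a small multiple of $h$, and apply that lemma to each piece. Integrating in $c$, we get
\begin{equation*}
\iint_Z|a^z|^2\dd x\,\frac{\mathrm dt}t\lesssim h^{-2}\lambda^{-2}[a]^2.
\end{equation*}
By the Cauchy-Schwarz inequality,
\begin{equation*}
\|a\,(1-P)P_\lambda g\|_{L^1}\lesssim h^{-1}\sup_z\|a^zg\|_{L^1}\lesssim h^{-2}|\lambda|^{-1}\Big(\int_Jt\|g\|_2^2\dd t\Big)^{1/2}[a].
\end{equation*}
Now \eqref{pb} follows from Lemma \ref{duh} and \eqref{g}.

For \eqref{pc}, let $t_0\le t'\le t$, $x\in\operatorname{supp}\tilde\chi(t)$ and $(x',t')\in Z$. The kernel of $PS(t-t')$ at $x-x'$ is an oscillatory integral. On the support of the symbol, the derivative of its phase satisfies
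\begin{equation*}
x-x'+3\xi^2(t-t')\le-(\varsigma+6h)t+(\varsigma+2h)t'+(\varsigma+5h)(t-t')\le-ht.
\end{equation*}
This derivative is also at most $-|x|/2$ when $|x|\ge Ct$. Each integration by parts therefore gains a factor $C/(h^2(t+|x|))\lesssim(t+|x|)^{-3/4}$.

By the first bound in \eqref{g}, the functions $e$ and $\cL e=[\cL,\tilde\chi]\cD Pg+\tilde\chi Pg$, together with all their $x$-derivatives, are $O((t+|x|)^{-k})$ for every $k$. Since $e(t_0)=0$, Lemma \ref{duh} and Bernstein's inequality give \eqref{pc}.
\end{proof}

Fix $K\ge K_0$ that exceeds the bound in \eqref{pa} by at least $3$. We call an interval $J$ \emph{$\varsigma$-good} if there is $U$ with $\|U\|_{X(J)}\le K$ and $U=u$ on $\Omega_\varsigma(t)$ for all $t\in J$. This property passes to subintervals and to larger values of $\varsigma$. By Proposition \ref{rect},
\begin{equation}\label{base}
[T\sigma_1/\sigma_2,\,T]\ \text{ is $\sigma_2$-good for every }T\ge T_2.
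\end{equation}

\begin{lemma}\label{merge}
If $\eta$ is small enough, there is $h_0>0$ such that the following holds for $h\le h_0$. Let $J$ be as above. If $J$ is the union of two adjacent $\varsigma$-good intervals and $m(J)\le h^8$, then $J$ is $(\varsigma+7h)$-good.
\end{lemma}

\begin{proof}
We use the function $U'$ in \eqref{Up}. By Lemma \ref{parts}, its second and fourth terms have norm at most $1$ in $X(J)$ if $h_0$ is small.

On each of the two subintervals, $\chi u^4=\chi U^4$ for some $U$ of norm at most $K$. By \eqref{small}, Proposition \ref{gain} applies to $U$ and $\chi$. We extend the two Duhamel integrals to $J$ by the free evolution and add them. This shows that the third term has norm at most $C\varepsilon\le1$, provided $\eta$ is small in terms of $K$. This condition on $\eta$ does not involve $h$. Hence $\|U'\|_{X(J)}\le K$.
\end{proof}

\subsection{End of the proof}

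The number $\eta$ is now fixed, and constants may depend on $u$. Let $n(\varsigma,T)$ be the least number of $\varsigma$-good intervals in a partition of $[T_2,T]$. By \eqref{base}, $n(\varsigma,T)\lesssim1+\log T$ for all $\varsigma\ge\sigma_2$. We claim that, for $h\le h_0$,
\begin{equation}\label{rec}
n(\varsigma+7h,T)\le\tfrac12\,n(\varsigma,T)+Ch^{-8}.
\end{equation}

Indeed, by \eqref{base} the part of $[T_2,T]$ before time $h^{-8}$ splits into $O(1+\log(1/h))$ good intervals. On the remaining part, take an optimal partition for $\varsigma$ and group its intervals in adjacent pairs. By Lemma \ref{virial}, at most $Ch^{-8}$ pairs $J$ have $m(J)>h^8$. Each of the other pairs merges into one interval by Lemma \ref{merge}. This proves \eqref{rec}.

Choose $h_j=c(j+1)^{-2}$ with $c\le h_0$ so small that $7\sum_{j\ge0}h_j\le\sigma_3-\sigma_2$. Let $\varsigma_0=\sigma_3$ and $\varsigma_{j+1}=\varsigma_j-7h_j$. Iterating \eqref{rec} gives
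\begin{equation*}
n(\sigma_3,T)\le2^{-l}n(\varsigma_l,T)+C\sum_{j<l}2^{-j}h_j^{-8}.
\end{equation*}
Letting $l\to\infty$, we conclude that $n(\sigma_3,T)$ is bounded independently of $T$.

\medskip

Next we improve the regularity. Fix $h\le1$ with $35h\le\sigma'-\sigma_3$, and put $t_0=\max\{T_2,h^{-8}\}$. Let $\mathrm H(s,\varsigma)$ be the following statement: for every $T$, the interval $[t_0,T]$ splits into boundedly many intervals, on each of which $u$ coincides on $\Omega_\varsigma(t)$ with a function of bounded $X^s$ norm. Both bounds are required to be independent of $T$.

We have just proved $\mathrm H(\frac13,\sigma_3)$. Apply \eqref{Up} on $[t_0,T]$. Lemmas \ref{duh}, \ref{quint}, \ref{virial} and \ref{parts} show that $\mathrm H(s,\varsigma)$ implies $\mathrm H(s+\frac16,\varsigma+7h)$ for $s\le\frac56$. After four steps we obtain $\mathrm H(1,\sigma_3+28h)$.

We use \eqref{Up} once more, with $\varsigma=\sigma_3+28h$. By $\mathrm H(1,\varsigma)$, Lemma \ref{quint} and \eqref{var}, the function
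\begin{equation*}
t\mapsto\int_{t_0}^tS(-t')P_\lambda\partial_x(\chi u^4)\dd t'
\end{equation*}
has $2$-variation $O(d^1_\lambda)$ on $[t_0,\infty)$ as a function with values in $L^2$. It therefore has a limit as $t\to\infty$. Since $\sum_\lambda(1+|\lambda|)d^1_\lambda<\infty$, the sum over $\lambda$ converges in $H^1$ as $t\to\infty$.

For the source $(1-P)g$, let $\varsigma+h\le c\le\varsigma+2h$. On each of the two half-lines that support $1-P$, the function $\xi^3-c\xi$ has derivative at least $c_h(1+\xi^2)$. Plancherel's theorem in $t$ gives
\begin{equation*}
\int_\R\big|\big(S(t)(1-P)f\big)(-ct)\big|^2\dd t\lesssim\|f\|_{H^{-1}}^2.
\end{equation*}
Integrating in $c$ and using duality, we find for every interval $I\subset[t_0,\infty)$ that
\begin{equation*}
\Big\|\int_IS(-t)(1-P)g\dd t\Big\|_{H^1}^2\lesssim\int_It\|g\|_2^2\dd t.
\end{equation*}
The right side is finite for $I=[t_0,\infty)$, by \eqref{g} and Lemma \ref{virial}.

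Thus $S(-t)(U'(t)-e(t))$ converges in $H^1$ to some $u_+$. Since $\|e(t)\|_{H^1}\to0$ and $U'=u$ on $\Omega_{\sigma'}(t)$, Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For $f\in H^1$ we have $\|S(t)f\|_\infty\to0$. Hence convergence to a free wave in $H^1(\Omega_\sigma(t))$ implies $\sigma_*\le\sigma$. This proves the last assertion.

The scaling multiplies $M$ by $\kappa^{1/3}$, $E$ by $\kappa^{7/3}$, and speeds by $\kappa^2$. Assume $u\ne0$ and take $\kappa=c\,(M^7+|E|)^{-3/7}$, with $c=c(q)$ small. By \eqref{gn}, the rescaled solution satisfies \eqref{hyp} with $A=1$, $\sigma=1$ and $\sigma'=2$. Theorem \ref{main} gives $\sigma_*\le2\kappa^{-2}$.

Let $\Pi_\sigma$ be the Fourier projection to $\{3\xi^2\ge\sigma\}$. By non-stationary phase and density,
\begin{equation}\label{sp}
\|\mathbf 1_{\Omega_\sigma(t)}S(t)f-S(t)\Pi_\sigma f\|_2\to0\quad\text{for every } f\in L^2.
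\end{equation}
For each $\sigma>\sigma_*$, Theorem \ref{main} provides a scattering state on $\Omega_\sigma(t)$. Let $u_+^\sigma$ be its image under $\Pi_\sigma$. By \eqref{sp}, $\partial_x^ju_+^\sigma$ is the $L^2$ limit of $S(-t)\mathbf 1_{\Omega_\sigma(t)}\partial_x^ju(t)$ for $j=0,1$. Consequently the functions $u_+^\sigma$ are bounded in $H^1$, and $\Pi_{\tilde\sigma}u_+^\sigma=u_+^{\tilde\sigma}$ for $\tilde\sigma>\sigma$. They converge in $H^1$ as $\sigma\downarrow\sigma_*$, and the limit $u_+$ satisfies \eqref{conv}.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s4}

\begin{proof}
Assume (ii). Since $u(t)-S(t)u_+$ is bounded in $L^2$, it tends to zero in $L^\infty$. As $\|S(t)u_+\|_\infty\to0$, we obtain (i).

Assume (i). Then $\sigma_*=0$, and Corollary \ref{cor} provides $u_+\in H^1$ satisfying \eqref{conv} for every $\sigma>0$. It remains to study the region $x\ge-\varepsilon t$. Constants below may depend on $u$ but not on $\varepsilon$.

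Fix $\varepsilon>0$ and let $t$ be large. We use time-independent, nondecreasing weights $\varphi$ with $0\le\varphi\le1$ and $|\varphi^{(k)}|\lesssim(\varepsilon t)^{-k}$. By \eqref{k1} and \eqref{k2}, for $0\le t_1\le t_2\le t$,
\begin{align}
\int\varphi u^2(t_2)+3\int_{t_1}^{t_2}\!\!\int\varphi'u_x^2&\le\int\varphi u^2(t_1)+o(1),\label{m1}\\
\int\varphi\Big(u_x^2-\frac25u^5\Big)(t_2)&\le\int\varphi\Big(u_x^2-\frac25u^5\Big)(t_1)+o(1).\label{m2}
\end{align}
The errors are bounded by
\begin{equation*}
\frac C{\varepsilon t}\int_0^t\|u(t')\|_\infty^3\dd t'+\frac{Ct}{(\varepsilon t)^3},
\end{equation*}
which tends to zero as $t\to\infty$ by (i). Note also that $\int|u(t')|^5\dd x\to0$ as $t'\to\infty$.

First take $t_1=0$, with $\varphi=0$ for $x\le\varepsilon t/2$ and $\varphi=1$ for $x\ge\varepsilon t$. We obtain
\begin{equation}\label{right}
\sup_{t/2\le t'\le t}\int_{x\ge\varepsilon t}(u^2+u_x^2)(t')\dd x\to0.
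\end{equation}
Next apply \eqref{m1} on $[t/2,t]$, with $\varphi'\gtrsim(\varepsilon t)^{-1}$ on $[-3\varepsilon t,\varepsilon t]$. Together with \eqref{right}, this gives a time $t_1\in[t/2,t]$ such that
\begin{equation*}
\int_{x\ge-3\varepsilon t}u_x^2(t_1)\dd x\le C\varepsilon+o(1).
\end{equation*}
Finally apply \eqref{m2} between $t_1$ and $t$, with $\varphi=0$ for $x\le-3\varepsilon t$ and $\varphi=1$ for $x\ge-\varepsilon t$. We conclude that
\begin{equation*}
\limsup_{t\to\infty}\int_{x\ge-\varepsilon t}u_x^2(t)\dd x\le C\varepsilon.
\end{equation*}

By \eqref{sp}, the free wave $S(t)u_+$ satisfies the same bound. Combining these two bounds with \eqref{conv} for $\sigma=\varepsilon$ gives
\begin{equation*}
\limsup_{t\to\infty}\|\partial_x(u(t)-S(t)u_+)\|_2^2\le C\varepsilon.
\end{equation*}
Letting $\varepsilon\to0$ proves (ii).

The state in (ii) is unique. The last assertion of the theorem follows from \eqref{conv}, from \eqref{right}, and from the fact that $\|S(t)u_+\|_{H^1(x\ge\varepsilon t)}\to0$.
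\end{proof}

\end{document}
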